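\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Sb}{\mathbb S^1}
\newcommand{\Hb}{\mathbb H^2}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\d}{\mathrm d}

\begin{document}

\title{Coarse rigidity for Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an orbit of a non-Fuchsian Hitchin group in the symmetric space, regarded as an abstract metric space up to bounded additive error, determines the group up to commensurability. The same holds for every Zariski dense Borel Anosov surface group in a simple Lie group of higher rank, although it fails in rank one. We also show that a $C^1$ diffeomorphism of the flag manifold which carries an arc of a non-Fuchsian Hitchin limit curve into another Hitchin limit curve is projective, up to duality, on that arc. No equivariance is assumed in these results. They follow from a rigidity theorem for pairs of conformal measures on the circle.
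\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A representation of a closed surface group into $\PSL(d,\Rb)$ is \emph{Fuchsian} if it is discrete, faithful and has image in an irreducible copy of $\PSL(2,\Rb)$. It is \emph{Hitchin} if it can be deformed to a Fuchsian representation. By work of Labourie \cite{Lab}, the orbits of all Hitchin groups in the symmetric space $X=\PSL(d,\Rb)/\mathsf{PSO}(d)$ are quasi-isometric to the hyperbolic plane. Finer information survives if one allows only additive errors. Recall that a map $F$ between metric spaces is a \emph{rough similarity} if there is $c>0$ such that
$$\sup_{p,q}\big|\d(F(p),F(q))-c\,\d(p,q)\big|<\infty,$$
and that it is a \emph{rough isometry} if, in addition, $c=1$ and its image is coarsely dense. The exponential growth rate of an orbit is invariant under rough isometries. The entropy rigidity theorem of Potrie--Sambarino \cite{PS}, extended to cusped surfaces by Canary--Zhang--Zimmer \cite{CZZ}, says that this one invariant recognizes the Fuchsian representations.

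Our main result completes the classification of these orbits up to rough isometry. Throughout the paper, $\Gamma$ and $\Gamma'$ are torsion-free cocompact Fuchsian groups, possibly of different genera. Two subgroups of $\PSL(d,\Rb)$ are \emph{commensurable} if, after applying an automorphism of $\PSL(d,\Rb)$ to one of them, their intersection has finite index in both.

\begin{theorem}[see Section \ref{sec:rough}]\label{thm:main}
Let $\rho:\Gamma\to\PSL(d,\Rb)$ and $\rho':\Gamma'\to\PSL(d,\Rb)$ be Hitchin representations. The orbits of $\rho(\Gamma)$ and $\rho'(\Gamma')$ in $X$ are roughly isometric if and only if either
\begin{enumerate}
\item both representations are Fuchsian, or
\item $\rho(\Gamma)$ and $\rho'(\Gamma')$ are commensurable.
\end{enumerate}
\end{theorem}

Positivity plays no role in this phenomenon. The next theorem also applies, for instance, to Zariski dense Anosov deformations of Barbot representations and of Hitchin representations in complex groups.

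\begin{theorem}[see Section \ref{sec:rough}]\label{thm:anosov}
Let $G$ and $G'$ be connected non-compact simple Lie groups with trivial center, and suppose that $G$ has real rank at least two. Let $\rho:\Gamma\to G$ and $\rho':\Gamma'\to G'$ be Zariski dense Borel Anosov representations. There is a rough similarity from an orbit of $\rho(\Gamma)$ to an orbit of $\rho'(\Gamma')$, in the respective symmetric spaces, if and only if there is an isomorphism $\tau:G\to G'$ such that $\tau(\rho(\Gamma))\cap\rho'(\Gamma')$ has finite index in both groups.
\end{theorem}

The assumption on the rank is necessary. Quasi-Fuchsian groups with the same critical exponent have bi-Lipschitz equivalent limit sets, by Falconer--Marsh \cite{FM}, and hence roughly isometric orbits, by Bonk--Schramm \cite{BS}. So for quasi-Fuchsian groups entropy is a complete invariant, while in higher rank the orbit remembers the group.

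The same circle of ideas shows that an arbitrarily short arc of the limit curve remembers the group. Let $\xi=(\xi^1,\dots,\xi^{d-1})$ and $\xi'$ denote the limit maps of $\rho$ and $\rho'$, which take values in the manifold $\Fc$ of complete flags in $\Rb^d$. Automorphisms of $\PSL(d,\Rb)$ act on $\Fc$ as projective transformations and dualities.

\begin{theorem}[see Section \ref{sec:curves}]\label{thm:curves}
Let $\rho:\Gamma\to\PSL(d,\Rb)$ and $\rho':\Gamma'\to\PSL(d,\Rb)$ be Hitchin, with $\rho$ not Fuchsian. Suppose that $I\subset\Sb$ is an open arc, and that $\Psi$ is a $C^1$ diffeomorphism between open subsets of $\Fc$ which maps $\xi(I)$ into $\xi'(\Sb)$. Then $\Psi$ agrees on $\xi(I)$ with an automorphism of $\PSL(d,\Rb)$, and $\rho(\Gamma)$ and $\rho'(\Gamma')$ are commensurable.
\end{theorem}

For $d=3$ it follows that a local $C^2$ diffeomorphism between the boundaries of two divisible strictly convex planar domains, other than ellipses, is projective (Corollary \ref{cor:convex}). Theorem \ref{thm:two curves} gives a bi-Lipschitz version of Theorem \ref{thm:curves}.

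All of these results come from Theorem \ref{thm:pairs}, which concerns pairs of conformal measures on the circle. One such measure carries no information, since any two can be matched by a homeomorphism. We show that if two of them can be matched simultaneously, up to bounded error and on some arc, then the groups involved are commensurable. The simplest case concerns the singular homeomorphisms of classical Teichm\"uller theory.

\begin{corollary}[see Section \ref{sec:pairs}]\label{cor:mostow}
Let $h$ and $h'$ be homeomorphisms of $\Sb$ which conjugate $\Gamma$ and $\Gamma'$, respectively, to Fuchsian groups, and suppose that $h\notin\PGL(2,\Rb)$. If $h'\circ f_1=f_2\circ h$ on some arc, for bi-Lipschitz maps $f_1$ and $f_2$, then $h'\circ A_1=A_2\circ h$ on $\Sb$ for some $A_1,A_2\in\PGL(2,\Rb)$.
\end{corollary}

Earlier rigidity theorems of this kind for Anosov groups begin with an isomorphism between the groups. Examples are the marked length spectrum rigidity of Bridgeman--Canary--Labourie--Sambarino \cite{BCLS} and the bi-Lipschitz rigidity of Canary--Oh--Zimmer \cite{COZ}. Our task is to construct such an isomorphism. In this respect Theorems \ref{thm:main} and \ref{thm:anosov} are closer to the classification of non-uniform rank one lattices by Schwartz \cite{Sch}.

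The proof borrows several ideas. As in \cite{Sch}, we magnify a boundary map at a point of differentiability. We do this twice, because the two measures are mutually singular. The resulting objects are sceneries, in the spirit of Sullivan \cite{Sul}, Bedford--Fisher \cite{BF} and Hochman \cite{Hoc}. The key step, Proposition \ref{prop:injective}, says that nearby unit tangent vectors have different sceneries. Its proof turns two nearby points into a translation, as in Ratner's work on horocycle flows \cite{Rat}. The leafwise affine structures that we use are studied in detail by Tholozan \cite{Tho}.

Our arguments depend on the order of the circle and on the compactness of the surface. They do not settle the corresponding questions for cusped Hitchin representations, or for Anosov groups whose boundary is not a circle.

\section{Background}

\subsection{Anosov representations}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors. Let $\mathfrak a^+\subset\mathfrak a$ be a closed Weyl chamber, and let $\kappa,\lambda:G\to\mathfrak a^+$ be the Cartan and Jordan projections. For a suitable base point $o$ of the symmetric space we have $\d(o,g(o))=\|\kappa(g)\|$, where the norm comes from an inner product $\langle\cdot,\cdot\rangle$ invariant under the Weyl group. If $v\in\mathfrak a^+$ is non-zero, then $\langle v,\cdot\rangle$ is positive on the interior of $\mathfrak a^+$.

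Fix $b_0\in\Hb$ and write $\Sb=\partial\Hb$. A representation $\rho:\Gamma\to G$ is \emph{Borel Anosov} if every simple root of $\kappa(\rho(\gamma))$ grows at least linearly in $\d(b_0,\gamma(b_0))$. We abbreviate $\kappa(\gamma)=\kappa(\rho(\gamma))$ and $\lambda(\gamma)=\lambda(\rho(\gamma))$, and use primes for the objects attached to $\rho'$. The attracting and repelling fixed points of $\gamma$ are $\gamma^+$ and $\gamma^-$.

The following facts are standard, see Sambarino \cite{Sam1,Sam2} and Canary--Zhang--Zimmer \cite{CZZ2}. In part (2), $m$ is the Patterson--Sullivan measure, and $\sigma$ and $w$ come from the Iwasawa cocycle and the Gromov product.

\begin{theorem}\label{thm:PS}
Let $\rho:\Gamma\to G$ be Borel Anosov.
\begin{enumerate}
\item For each $R$ there is $C$ such that $\|\kappa(\eta\gamma)-\kappa(\eta)-\kappa(\gamma)\|\le C$ whenever the segment from $\eta^{-1}(b_0)$ to $\gamma(b_0)$ passes within $R$ of $b_0$.
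\item Suppose that $\phi\in\mathfrak a^*$ is positive on the interior of $\mathfrak a^+$. There exist $\delta>0$, continuous cocycles $\sigma,\bar\sigma:\Gamma\times\Sb\to\Rb$, an atomless probability measure $m$ of full support on $\Sb$, and a positive continuous function $w$ on pairs of distinct points, such that
$$m(\gamma A)=\int_Ae^{-\delta\sigma(\gamma,x)}\,dm(x),\qquad w(\gamma y,\gamma x)=e^{\delta\bar\sigma(\gamma,y)+\delta\sigma(\gamma,x)}w(y,x),$$
and $\sigma(\gamma,\gamma^+)=\phi(\lambda(\gamma))$. Moreover, for each $R$ there is $C$ such that $|\sigma(\gamma,x)-\phi(\kappa(\gamma))|\le C$ whenever the ray from $\gamma^{-1}(b_0)$ to $x$ passes within $R$ of $b_0$.
\end{enumerate}
\end{theorem}

\subsection{Hitchin representations}

\begin{theorem}\label{thm:hitchin}
Let $\rho:\Gamma\to\PSL(d,\Rb)$ be Hitchin.
\begin{enumerate}
\item {\rm(\cite{Lab})} The representation $\rho$ is Borel Anosov. Its limit map $\xi:\Sb\to\Fc$ sends distinct points to transverse flags, and sends $\gamma^+$ to the attracting flag of $\rho(\gamma)$.
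\item {\rm(\cite{PS,PSW})} For each $k$, the set $\xi^k(\Sb)$ is a $C^1$ submanifold of $\Gr_k(\Rb^d)$. Its tangent line at $\xi^k(x)$ is that of the circle $\{P:\xi^{k-1}(x)\subset P\subset\xi^{k+1}(x)\}$.
\item {\rm(\cite{Sam3})} The Lie algebra of the Zariski closure of $\rho(\Gamma)$ is conjugate to $\mathfrak{sl}(d,\Rb)$, to $\mathfrak{sp}(d,\Rb)$, to $\mathfrak{so}(n,n+1)$ with $d=2n+1$, to $\mathfrak g_2$ with $d=7$, or to the irreducible $\mathfrak{sl}(2,\Rb)$. In the last case $\rho$ is Fuchsian.
\end{enumerate}
\end{theorem}

\subsection{Marked length spectra}
Benoist \cite{Ben} proved that the closed cone spanned by the Jordan projections of a Zariski dense subgroup of a semisimple group is convex and has non-empty interior. In particular, the Jordan projections of a non-Fuchsian Hitchin group are not all proportional. We recall another well-known consequence.

\begin{lemma}\label{lem:marked}
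Let $\rho:\Gamma_0\to G$ and $\rho':\Gamma_0\to G'$ be representations. Suppose that the identity components $H$ and $H'$ of their Zariski closures are non-compact and simple, with trivial center. If $\phi\circ\lambda=\phi'\circ\lambda'\not\equiv0$ on $\Gamma_0$ for some linear functionals $\phi$ and $\phi'$, then there is an isomorphism $\tau:H\to H'$ such that $\rho'=\tau\circ\rho$ on a finite index subgroup.

If $G=G'=\PSL(d,\Rb)$ and both images are Hitchin groups, then $\tau$ extends to an automorphism of $\PSL(d,\Rb)$.
\end{lemma}

\begin{proof}
Pass to a finite index subgroup so that $(\rho,\rho')$ takes values in $H\times H'$. If its image were Zariski dense, then the identity $\phi(\lambda(\exp u))=\phi'(\lambda'(\exp u'))$ would hold for all $(u,u')$ in Benoist's cone. Rescaling $u$ alone shows that both sides vanish on the interior of the cone, and hence on the whole cone. This is a contradiction. By Goursat's lemma, the Zariski closure of the image is therefore the graph of an isomorphism.

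For fixed $d$, isomorphic Lie algebras in Theorem \ref{thm:hitchin}(3) are conjugate. Apart from $\mathfrak{sl}(d,\Rb)$ they have no diagram automorphisms, so their automorphisms are induced by elements of $\PGL(d,\Rb)$. This proves the last claim.
\end{proof}

\section{Affine structures and sceneries}

In this section we attach to a pair of conformal measures a compact family of homeomorphisms of $\Rb$, parametrized by the unit tangent bundle of the surface. We then show that the parametrization is locally injective.

\subsection{Affine structures}
For $y\in\Sb$, let $L_y=\Sb-\{y\}$, ordered by the orientation of the circle.

\begin{definition}
An \emph{affine structure} for $\Gamma$ is a family $\mu=\{\mu_y\}_{y\in\Sb}$ of measures on the lines $L_y$ with the following properties.
\begin{enumerate}
\item $d\mu_y(x)=w(y,x)\,dm(x)$, where $m$ is a finite atomless measure of full support on $\Sb$, and $w$ is a positive continuous function on pairs of distinct points.
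\item For all $\gamma\in\Gamma$ and $y\in\Sb$, the measure $\gamma_*\mu_y$ is proportional to $\mu_{\gamma y}$.
\end{enumerate}
We call $m$ the \emph{base measure}. The \emph{length function} $\ell_\mu$ is defined on non-trivial elements by $\mu_{\gamma^-}(\gamma A)=e^{-\ell_\mu(\gamma)}\mu_{\gamma^-}(A)$. Two affine structures $\mu$ and $\nu$ are \emph{distinct} if $\mu_y$ and $\nu_y$ fail to be proportional for some $y$.
\end{definition}

Structures with different length functions are distinct. The basic example is the \emph{Lebesgue structure} $d\mu_y=dx/|x-y|^2$ on the unit circle.

\begin{example}\label{ex:PS}
The data $m$ and $w$ in Theorem \ref{thm:PS}(2) define an affine structure $\mu^\phi$, because $\mu^\phi_{\gamma y}(\gamma A)=e^{\delta\bar\sigma(\gamma,y)}\mu^\phi_y(A)$. The transformation rule for $w$ at $(\gamma^-,\gamma^+)$ gives $\bar\sigma(\gamma,\gamma^-)=-\sigma(\gamma,\gamma^+)$. So the length function is $\delta\,\phi\circ\lambda$.
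\end{example}

Let $\Tc$ be the space of triples $t=(y,a,b)$ with $a<b$ in $L_y$. The group $\PSL(2,\Rb)$ acts simply transitively on $\Tc$, and we fix an invariant Riemannian distance $\d_\Tc$. The quotient $\Gamma\backslash\Tc$ is compact. We say that a sequence $(y_n,a_n,b_n)$ \emph{collapses to $x$} if $a_n,b_n\to x$ and $y_n$ stays outside a neighborhood of $x$. We will use two elementary facts.
\begin{enumerate}
\item[(T1)] If $(y_n,a_n,b_n)$ and $(y'_n,a_n,b_n)$ both collapse to $x$, then the distance between them tends to $0$.
\item[(T2)] If two sequences at bounded distance collapse to $x$ and $x'$, then $x=x'$.
\end{enumerate}

For $t=(y,a,b)$, define the increasing function $h_t:L_y\to\Rb$ by
$$h_t(a)=0\qquad\text{and}\qquad dh_t=\frac{d\mu_y}{\mu_y([a,b])}.$$
Then $h_t(x)$ is jointly continuous in $t$ and $x$, and $h_{\gamma t}\circ\gamma=h_t$ for $\gamma\in\Gamma$.

\begin{lemma}
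Each $h_t$ is a homeomorphism onto $\Rb$.
\end{lemma}

\begin{proof}
Let $g_t\in\PSL(2,\Rb)$ take $(\infty,0,1)$ to $t$. The function $t\mapsto h_t(g_t(2))$ is continuous, $\Gamma$-invariant and greater than $1$, so it is at least $1+\epsilon$ for some $\epsilon>0$. By induction, $h_t(g_t(2^n))\ge(1+\epsilon)^n$. The other end of $L_y$ is treated in the same way.
\end{proof}

Let $B$ be the group of increasing affine maps of $\Rb$. It acts continuously on $\Tc$, on the right, by
$$t\beta=\big(y,\ h_t^{-1}(\beta(0)),\ h_t^{-1}(\beta(1))\big),\qquad\text{so that}\qquad h_{t\beta}=\beta^{-1}\circ h_t.$$
This action commutes with $\Gamma$, and its orbits are the fibers of $t\mapsto y$. Since $\Gamma$ acts minimally on $\Sb$, we obtain:
\begin{enumerate}
\item[(T3)] A closed subset of $\Tc$ which is invariant under $\Gamma$ and $B$ is either empty or all of $\Tc$.
\end{enumerate}

\subsection{Sceneries}
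Let $\nu$ be a second affine structure for $\Gamma$, with charts $k_t:L_y\to\Rb$. The action of $B$ is always the one defined by $\mu$. The \emph{scenery} of $(\mu,\nu)$ at $t$ is
$$s_t=k_t\circ h_t^{-1}.$$
It is an increasing homeomorphism of $\Rb$ which fixes $0$ and $1$. The map $t\mapsto s_t$ is $\Gamma$-invariant and continuous for the topology of locally uniform convergence. Hence it is uniformly continuous, and its image is compact. Moreover,
\begin{equation}\label{eq:zoom}
s_{t\beta}(u)=\frac{s_t(\beta(u))-s_t(\beta(0))}{s_t(\beta(1))-s_t(\beta(0))}\qquad\text{for all }\beta\in B.
\end{equation}
In particular, $s_{t\beta}$ depends only on $s_t$ and $\beta$. Let $\theta_v\in B$ denote translation by $v$.

\begin{lemma}\label{lem:singular}
Suppose that $\mu$ and $\nu$ are distinct. Then
\begin{enumerate}
\item their base measures are mutually singular, and
\item there is no $t\in\Tc$ with $s_{t\theta_1}=s_t$.
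\end{enumerate}
\end{lemma}

\begin{proof}
(1): If not, then $s_t$ has a finite positive derivative at some point $p$. Let $\beta_n(u)=p+u/n$. By \eqref{eq:zoom}, $s_{t\beta_n}\to\id$, so the identity is a scenery. By (T3) every scenery is the identity, which means that $\mu_y$ and $\nu_y$ are always proportional.

(2): Suppose that $s_{t\theta_1}=s_t$, and let $t_n=t\beta_n$, where now $\beta_n(u)=nu$. Then $s_{t_n\theta_v}=s_{t_n}$ for all $v\in\frac1n\mathbb Z$. If $s$ is a subsequential limit of $s_{t_n}$, then by \eqref{eq:zoom} every translation $\theta_v$ multiplies the measure $ds$ by a constant. This constant is continuous and multiplicative in $v$, so it equals $e^{cv}$ for some $c$. Hence $e^{-cu}\,ds(u)$ is translation invariant, and the scenery $s$ is smooth. This contradicts (1).
\end{proof}

\begin{proposition}\label{prop:injective}
If $\mu$ and $\nu$ are distinct, then there is $\epsilon_0>0$ such that $s_t\ne s_{t'}$ whenever $0<\d_\Tc(t,t')<\epsilon_0$.
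\end{proposition}

\begin{proof}
Suppose not. By cocompactness, there are triples $t_n\ne t_n'$ with $s_{t_n}=s_{t_n'}$ which converge to the same triple $(y,a,b)$. Let $y_n$ and $y_n'$ be their first entries, and set
$$F_n=h_{t_n'}^{-1}\circ h_{t_n}=k_{t_n'}^{-1}\circ k_{t_n}:L_{y_n}\to L_{y_n'}.$$
Extend $F_n$ to $\Sb$ by $F_n(y_n)=y_n'$. Then $F_n(t_n)=t_n'$, so $F_n\ne\id$. Since $F_n$ is affine in both systems of charts,
\begin{equation}\label{eq:same}
s_{F_n(z)}=s_z\qquad\text{for every $z\in\Tc$ with first entry }y_n.
\end{equation}
The derivative of $F_n$ with respect to the base measure $m$ of $\mu$ is the continuous function
$$F_n'(x)=c_n\frac{w(y_n,x)}{w(y_n',F_n(x))},$$
where $c_n$ is the ratio of the normalizing constants of $h_{t_n'}$ and $h_{t_n}$. So $F_n\to\id$ and $F_n'\to1$, locally uniformly on $L_y$.

We claim that, after modifying the sequence, there are points $x_n\to x$ such that $F_n(x_n)\ne x_n$, the points $y_n$ and $y_n'$ stay away from $x$, and
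\begin{equation}\label{eq:steps}
F_n(x_n)\to x,\qquad F_n^2(x_n)\to x,\qquad \frac{m(F_n(J_n))}{m(J_n)}\to1.
\end{equation}
Here $J_n$ is the short arc between $x_n$ and $F_n(x_n)$. If infinitely many $F_n$ move a point $x_n\in[a,b]$, it suffices to pass to a subsequence. Otherwise, fix a large $N$ such that $F_N$ is the identity on $[a,b]$. The component of the fixed set of $F_N$ in $L_{y_N}$ which contains $[a,b]$ is not all of $L_{y_N}$, so it has an endpoint $x\in L_{y_N}$. Then $x=F_N(x)\ne y_N'$ and $F_N'(x)=1$, and $x$ is a limit of points $x_n$ which are moved by $F_N$. In this case we replace every $F_n$, $y_n$ and $y_n'$ by $F_N$, $y_N$ and $y_N'$. This proves the claim, and \eqref{eq:same} still holds.

Suppose that $x_n<F_n(x_n)$ along a subsequence, and let $z_n=(y_n,x_n,F_n(x_n))$. By \eqref{eq:steps} and the continuity of $w$, we have $h_{z_n}(F_n^2(x_n))\to2$. Thus
$$(y_n,F_n(x_n),F_n^2(x_n))=z_n\beta_n\qquad\text{where}\qquad\beta_n\to\theta_1.$$
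By (T1), the distance from this triple to $F_n(z_n)=(y_n',F_n(x_n),F_n^2(x_n))$ tends to $0$. Pass to a subsequence so that $z_n\to z$ modulo $\Gamma$. Then \eqref{eq:same} and uniform continuity give $s_{z\theta_1}=s_z$, which contradicts Lemma \ref{lem:singular}.

If instead $F_n(x_n)<x_n$, we take $z_n=(y_n,F_n(x_n),x_n)$. We then obtain $s_{z\theta_{-1}}=s_z$, which is again a contradiction.
\end{proof}

\section{Rigidity of pairs of affine structures}\label{sec:pairs}

Let $\mu$ and $\mu'$ be affine structures for $\Gamma$ and $\Gamma'$, with base measures $m$ and $m'$. A homeomorphism $f$ between open arcs is \emph{$(\mu,\mu')$-bi-Lipschitz} if the ratios $m'(f(J))/m(J)$ are bounded away from $0$ and $\infty$, as $J$ ranges over subarcs. It is \emph{$(\mu,\mu')$-smooth} if $f^*m'$ has a positive continuous density with respect to $m$. A homeomorphism $\Phi$ of $\Sb$ is an \emph{isomorphism} from $\mu$ to $\mu'$ if $\Phi_*\mu_y$ is proportional to $\mu'_{\Phi(y)}$ for every $y$.

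\begin{theorem}\label{thm:pairs}
Let $\mu,\nu$ be distinct affine structures for $\Gamma$, and let $\mu',\nu'$ be affine structures for $\Gamma'$. Suppose that a homeomorphism $f$ between open arcs is both $(\mu,\mu')$-bi-Lipschitz and $(\nu,\nu')$-bi-Lipschitz. Then there is a homeomorphism $\Phi$ of $\Sb$ such that:
\begin{enumerate}
\item $\Phi$ is an isomorphism from $\mu$ to $\mu'$ and from $\nu$ to $\nu'$.
\item $\Gamma_0=\Gamma\cap\Phi^{-1}\Gamma'\Phi$ has finite index in both $\Gamma$ and $\Phi^{-1}\Gamma'\Phi$.
\item $\ell_{\mu'}(\Phi\gamma\Phi^{-1})=\ell_\mu(\gamma)$ for all non-trivial $\gamma\in\Gamma_0$, and likewise for $\nu$.
\end{enumerate}
If instead $f$ is $(\mu,\mu')$-smooth and $(\nu,\nu')$-smooth, then $f$ is the restriction of such a homeomorphism $\Phi$.
\end{theorem}

\begin{remark*}
A bi-Lipschitz $f$ need not be the restriction of any such $\Phi$. For example, take $\Gamma'=\Gamma$ with the same structures, and let $f$ equal $\gamma$ on one component of $\Sb-\{\gamma^\pm\}$ and the identity on the other.
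\end{remark*}

The proof occupies most of this section. After conjugating $\Gamma'$ and its structures by a reflection, we may assume that $f$ is increasing. A smooth $f$ is bi-Lipschitz on small arcs, so the first hypothesis holds on some arc in either case. Write $h'$, $k'$ and $s'$ for the charts and sceneries of $(\mu',\nu')$. On primed triples, $B$ acts through $\mu'$. For $t\in\Tc$, let
$$P(t)=\{t'\in\Tc:\ s'_{t'}=s_t\}.$$
This set is $\Gamma'$-invariant. Moreover $P(\gamma t)=P(t)$ for $\gamma\in\Gamma$, and $P(t\beta)=P(t)\beta$ for $\beta\in B$.

\begin{lemma}\label{lem:zoom}
The set $P(t)$ is non-empty for some $t$.
\end{lemma}

\begin{proof}
Shrink the domain of $f$, and choose $y$ and $y'$ outside the closures of its domain and its range. In affine charts on $L_y$ and $L_{y'}$, the map $f$ is bi-Lipschitz in the usual sense, for either pair of structures.

Choose a point $x$ at which $f$ is differentiable in the charts of $\mu$ and $\mu'$. Let $x_n$ decrease to $x$, and set $t_n=(y,x,x_n)$ and $t_n'=(y',f(x),f(x_n))$. The maps
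$$f_n=h'_{t_n'}\circ f\circ h_{t_n}^{-1}\qquad\text{and}\qquad g_n=k'_{t_n'}\circ f\circ k_{t_n}^{-1}$$
are defined on intervals which exhaust $\Rb$. They fix $0$ and $1$, and satisfy
\begin{equation}\label{eq:intertwine}
g_n\circ s_{t_n}=s'_{t_n'}\circ f_n.
\end{equation}
By the choice of $x$, we have $f_n\to\id$. The maps $g_n$ are affine rescalings of a single bi-Lipschitz map and fix $0$ and $1$, so they are uniformly bi-Lipschitz. Pass to a subsequence so that $t_n\to z$ modulo $\Gamma$ and $t_n'\to z'$ modulo $\Gamma'$. By \eqref{eq:intertwine}, the map $g=s'_{z'}\circ s_z^{-1}$ is bi-Lipschitz.

We now magnify a second time. Choose $p\in\Rb$ so that $g$ is differentiable at $q=s_z(p)$. Let $\beta_n(u)=p+u/n$ and $r_n=s_z(p+1/n)-q$. By \eqref{eq:zoom},
$$s'_{z'\beta_n}\circ s_{z\beta_n}^{-1}(v)=\frac{g(q+r_nv)-g(q)}{g(q+r_n)-g(q)}\longrightarrow v.$$
If $(t,t')$ is a limit point of $(z\beta_n,z'\beta_n)$ modulo $\Gamma\times\Gamma'$, then $s'_{t'}=s_t$.
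\end{proof}

By Lemma \ref{lem:singular}, the common scenery is not the identity, so $\mu'$ and $\nu'$ are also distinct. Proposition \ref{prop:injective} then provides $\epsilon_0>0$ such that every $P(t)$ is $\epsilon_0$-separated.

\begin{lemma}\label{lem:cover}
Every $P(t)$ consists of the same finite, positive number of $\Gamma'$-orbits. The map $t\mapsto P(t)$ is uniformly continuous for the Hausdorff distance.
\end{lemma}

\begin{proof}
The set $\Gamma'\backslash P(t)$ is $\epsilon_0$-separated in the compact space $\Gamma'\backslash\Tc$, so its cardinality is bounded. Let $N\ge1$ be the largest value. If $t_n\to t$ and each $\Gamma'\backslash P(t_n)$ has $N$ points, then every subsequential Hausdorff limit of these sets has $N$ points and lies in $\Gamma'\backslash P(t)$. So it equals $\Gamma'\backslash P(t)$.

Thus the set where $N$ is attained is closed, and by (T3) it is all of $\Tc$. The same argument now shows that $P$ is continuous. It is uniformly continuous because $\Gamma\backslash\Tc$ is compact.
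\end{proof}

Since the sets $P(t)$ are $\epsilon_0$-separated, Lemma \ref{lem:cover} shows that $\{(t,t'):t'\in P(t)\}$ is a covering space of $\Tc$. It also shows that paths whose diameters tend to $0$ have lifts whose diameters tend to $0$.

Let $\Cc$ be the set of increasing homeomorphisms of $\Sb$ which are isomorphisms from $\mu$ to $\mu'$ and from $\nu$ to $\nu'$. A point of $P(t)$ only provides a map which is affine on one line $L_y$. The next lemma says that this map is automatically affine on all of them.

\begin{lemma}\label{lem:global}
For every $t\in\Tc$, the map $\Phi\mapsto\Phi(t)$ is a bijection from $\Cc$ to $P(t)$.
\end{lemma}

\begin{proof}
If $\Phi\in\Cc$, then $h'_{\Phi(t)}\circ\Phi=h_t$ and $k'_{\Phi(t)}\circ\Phi=k_t$. So the map is well defined and injective.

For $t'\in P(t)$, let $\Phi_{t,t'}$ be the extension to $\Sb$ of
$$(h'_{t'})^{-1}\circ h_t=(k'_{t'})^{-1}\circ k_t.$$
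It takes $t$ to $t'$, and we must show that it lies in $\Cc$. Write $\Phi=\Phi_{t,t'}$ and let $y_0$ be the first entry of $t$. For every triple $z$ with first entry $y_0$, we have $\Phi(z)\in P(z)$ and $\Phi_{z,\Phi(z)}=\Phi$.

Let $Y\subsetneq\Sb$ be any closed arc containing $y_0$, and choose an arc $[a,b]$ disjoint from $Y$. Lift the path $z(y)=(y,a,b)$, for $y\in Y$, to a path $z'(y)\in P(z(y))$ with $z'(y_0)=\Phi(z(y_0))$. Set $\Phi_y=\Phi_{z(y),z'(y)}$, so that $\Phi_{y_0}=\Phi$. By construction, $\Phi_y$ is affine on $L_y$ for both pairs of structures. So it suffices to show that $\Phi_y$ does not depend on $y$.

Let $[y_1,y_2]\subset Y$ and $x\notin[y_1,y_2]$, and let $x_n$ decrease to $x$. By (T1), the paths $z_n(y)=(y,x,x_n)$, for $y\in[y_1,y_2]$, have diameters tending to $0$. The path $y\mapsto\Phi_y(z_n(y))$ is a continuous lift of $z_n$, so its diameter also tends to $0$. Its endpoints collapse to $\Phi_{y_1}(x)$ and $\Phi_{y_2}(x)$, and these points are equal by (T2).

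Hence $\Phi_{y_1}$ and $\Phi_{y_2}$ agree outside $[y_1,y_2]$, and by continuity they also agree at $y_1$ and $y_2$. If $x\in(y_1,y_2)$, we apply this conclusion to $[y_1,x]$ and $[x,y_2]$ to get $\Phi_{y_1}(x)=\Phi_x(x)=\Phi_{y_2}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
By Lemmas \ref{lem:cover} and \ref{lem:global}, the set $\Gamma'\backslash\Cc$ is finite and non-empty. Let $\Phi\in\Cc$. The group $\Gamma$ acts on $\Gamma'\backslash\Cc$ by precomposition, and the stabilizer of $\Gamma'\Phi$ is $\Gamma_0$. So $\Gamma_0$ has finite index in $\Gamma$. Then $\Phi\Gamma_0\Phi^{-1}$ acts cocompactly on $\Tc$, so it has finite index in $\Gamma'$. This proves (1) and (2). Part (3) follows from the definition of the length functions.

Now suppose that $f$ is smooth for both pairs, and let $x$ be a point of its domain. Fix $y\ne x$ and $y'\ne f(x)$. For $a<b$ near $x$, let
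$$t(a,b)=(y,a,b)\qquad\text{and}\qquad t'(a,b)=(y',f(a),f(b)).$$
As $a,b\to x$, both rescalings of $f$ in \eqref{eq:intertwine} tend to the identity. So every limit point $(z,z')$ of these pairs modulo $\Gamma\times\Gamma'$ satisfies $z'\in P(z)$. By Lemma \ref{lem:cover}, there is an arc $U$ around $x$ such that $t'(a,b)$ lies within $\epsilon_0/3$ of $P(t(a,b))$ for all $a<b$ in $U$.

By Lemma \ref{lem:global}, there is then a unique $\Phi\in\Cc$ with
$$\d_\Tc\big(t'(a,b),\Phi(t(a,b))\big)<\epsilon_0/2.$$
This element is a locally constant function of $(a,b)$, so it is constant. Letting $b\to a$ and using (T2), we see that $f=\Phi$ on $U$. By Lemma \ref{lem:global}, two elements of $\Cc$ which agree on an arc are equal. So the same $\Phi$ works on the whole domain of $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mostow}]
Let $\mu$ and $\mu'$ be the Lebesgue structure, and let $\nu$ and $\nu'$ be its pullbacks by $h$ and $h'$. The automorphisms of the Lebesgue structure are the elements of $\PGL(2,\Rb)$, so $\mu$ and $\nu$ are distinct. Apply Theorem \ref{thm:pairs} to $f_1$, and take $A_1=\Phi$ and $A_2=h'\circ\Phi\circ h^{-1}$.
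\end{proof}

\section{Rough similarities}\label{sec:rough}

The Riemannian distance is a single function, while Theorem \ref{thm:pairs} requires two measures. In higher rank we obtain both, by looking at the orbit from two distant points.

\begin{proposition}\label{prop:rough}
Let $\rho:\Gamma\to G$ and $\rho':\Gamma'\to G'$ be Borel Anosov representations into semisimple groups. Suppose that the Jordan projections of $\rho(\Gamma)$ are not all proportional, and that there is a rough similarity from an orbit of $\rho(\Gamma)$ to an orbit of $\rho'(\Gamma')$. Then there are linear functionals $\phi,\phi'$ and an isomorphism $\iota:\Gamma_0\to\Gamma_0'$ between finite index subgroups of $\Gamma$ and $\Gamma'$ such that
$$\phi(\lambda(\gamma))=\phi'(\lambda'(\iota(\gamma)))>0\qquad\text{for all non-trivial }\gamma\in\Gamma_0.$$
\end{proposition}

\begin{proof}
We may regard the rough similarity as a map $F:\Gamma\to\Gamma'$ with $F(\id)=\id$ and
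\begin{equation}\label{eq:rough}
\|\kappa'(F(\eta)^{-1}F(\gamma))\|=c\,\|\kappa(\eta^{-1}\gamma)\|+O(1).
\end{equation}
The orbit maps of Anosov representations are quasi-isometric embeddings, so $F$ is one too. It therefore extends to a continuous injection $f:\Sb\to\Sb$, which must be a homeomorphism.

\emph{Step 1: measures of arcs.} Let $J$ be an arc of visual angle less than $\pi$ at $b_0$. Choose $\gamma_J\in\Gamma$ so that $\gamma_J(b_0)$ is as close as possible to the projection of $b_0$ onto the geodesic spanned by $J$. Then $\gamma_J^{-1}(J)$ has visual angle bounded below. Moreover, the rays from $\gamma_J^{-1}(b_0)$ to the points of $\gamma_J^{-1}(J)$ pass uniformly close to $b_0$. So for any $\phi$, $\delta$ and $m$ as in Theorem \ref{thm:PS}(2),
\begin{equation}\label{eq:shadow}
m(J)\asymp e^{-\delta\phi(\kappa(\gamma_J))}.
\end{equation}
The point $\gamma_J(b_0)$ is a coarse center of the triangle spanned by $b_0$ and the endpoints of $J$. By the Morse lemma, $F(\gamma_J)$ is at bounded distance from the corresponding element $\gamma'_{f(J)}\in\Gamma'$, for all sufficiently short arcs $J$.

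\emph{Step 2: linear functionals.} Choose non-trivial $\eta_1,\eta_2\in\Gamma$ so that the unit vectors $v_i=\lambda(\eta_i)/\|\lambda(\eta_i)\|$ are different. Choose a short closed arc $I$ which contains neither $\eta_1^-$ nor $\eta_2^-$. Fix $i\in\{1,2\}$ and write $F(\eta_i^{-n})=\zeta_n^{-1}$. Along a subsequence, $\kappa'(\zeta_n)/\|\kappa'(\zeta_n)\|$ converges to a unit vector $v_i'$ in the Weyl chamber of $G'$. Set
$$\phi_i=c\,\langle v_i,\cdot\rangle\qquad\text{and}\qquad\phi_i'=\langle v_i',\cdot\rangle.$$

There is $R$ such that, for every arc $J\subset I$ and all large $n$, the segment from $\eta_i^{-n}(b_0)$ to $\gamma_J(b_0)$ passes within $R$ of $b_0$. By the Morse lemma the same holds, with another constant, for the segment from $\zeta_n^{-1}(b_0)$ to $F(\gamma_J)(b_0)$. Apply \eqref{eq:rough} to the pairs $(\eta_i^{-n},\gamma_J)$ and $(\eta_i^{-n},\id)$, subtract, and use Theorem \ref{thm:PS}(1). This gives
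$$\|\kappa'(\zeta_n)+\kappa'(F(\gamma_J))\|-\|\kappa'(\zeta_n)\|=c\,\big(\|\kappa(\eta_i^n)+\kappa(\gamma_J)\|-\|\kappa(\eta_i^n)\|\big)+O(1),$$
with an error bounded independently of $J$ and $n$. Since $\kappa(\eta_i^n)/n\to\lambda(\eta_i)$ and $\|\kappa'(\zeta_n)\|\to\infty$, letting $n\to\infty$ yields
\begin{equation}\label{eq:linear}
\phi_i'(\kappa'(F(\gamma_J)))=\phi_i(\kappa(\gamma_J))+O(1)\qquad\text{for all arcs }J\subset I.
\end{equation}

\emph{Step 3: the boundary map is bi-Lipschitz.} Let $\delta_i,m_i$ and $\delta_i',m_i'$ be given by Theorem \ref{thm:PS}(2) for $(\rho,\phi_i)$ and $(\rho',\phi_i')$. By \eqref{eq:shadow} and \eqref{eq:linear},
$$m_i'(f(J))\asymp m_i(J)^{\delta_i'/\delta_i}\qquad\text{for all arcs }J\subset I.$$
Dividing $I$ into $N$ arcs of equal $m_i$-measure, we see that $N^{1-\delta_i'/\delta_i}\asymp1$ for all $N$. So $\delta_i'=\delta_i$, and the restriction of $f$ to $I$ is $(\mu^{\phi_i},\mu^{\phi_i'})$-bi-Lipschitz for $i=1,2$.

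The structures $\mu^{\phi_1}$ and $\mu^{\phi_2}$ are distinct. Indeed, if their length functions agreed on $\eta_1$ and $\eta_2$, we would have $\delta_1=\delta_2\langle v_1,v_2\rangle$ and $\delta_2=\delta_1\langle v_1,v_2\rangle$, which forces $v_1=v_2$. The proposition now follows from Theorem \ref{thm:pairs} and Example \ref{ex:PS}, with $\iota(\gamma)=\Phi\gamma\Phi^{-1}$, $\phi=\phi_1$ and $\phi'=\phi_1'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anosov}]
Since $G$ has rank at least two, Benoist's theorem shows that the Jordan projections of $\rho(\Gamma)$ are not all proportional. Given a rough similarity, we apply Proposition \ref{prop:rough}, and then apply Lemma \ref{lem:marked} to $\rho|_{\Gamma_0}$ and $\rho'\circ\iota$.

Conversely, an isomorphism of simple Lie groups induces a homothety of their symmetric spaces. An orbit of a group is at finite Hausdorff distance from any orbit of a finite index subgroup, so this homothety gives a rough similarity.
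\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The orbits of a Fuchsian representation are at finite Hausdorff distance from a totally geodesic hyperbolic plane, whose curvature depends only on $d$. Automorphisms of $\PSL(d,\Rb)$ induce isometries of $X$. So each of (1) and (2) gives a rough isometry.

Conversely, suppose that the orbits are roughly isometric and that (1) fails. By symmetry, we may assume that $\rho$ is not Fuchsian. Then its Jordan projections are not all proportional, and (2) follows from Proposition \ref{prop:rough} and Lemma \ref{lem:marked}.
\end{proof}

\section{Rigidity of limit curves}\label{sec:curves}

In this section $\rho:\Gamma\to\PSL(d,\Rb)$ and $\rho':\Gamma'\to\PSL(d,\Rb)$ are Hitchin, and $\alpha_1,\dots,\alpha_{d-1}$ are the simple roots. Let $m_k$ be the pullback to $\Sb$ of arc length on the $C^1$ curve $\xi^k(\Sb)$.

\begin{lemma}\label{lem:arclength}
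There is an affine structure $\mu^k$ for $\Gamma$ with base measure $m_k$ and length function $\alpha_k\circ\lambda$.
\end{lemma}

\begin{proof}
For $y\in\Sb$, let $A_y$ be the projective line of $\xi^{d-k+1}(y)/\xi^{d-k-1}(y)$, with the point $\xi^{d-k}(y)$ removed. This is an affine line. The Euclidean structure of $\Rb^d$ gives it a translation invariant measure, which depends continuously on $y$. If $P\in\Gr_k(\Rb^d)$ is transverse to $\xi^{d-k}(y)$, let $\pi_y(P)\in A_y$ be the image of the line $P\cap\xi^{d-k+1}(y)$.

Given $x\ne y$, choose a basis with $e_i\in\xi^i(x)\cap\xi^{d-i+1}(y)$. By Theorem \ref{thm:hitchin}(2), the curve $\xi^k(\Sb)$ is tangent at $\xi^k(x)$ to the path $u\mapsto\mathrm{Span}(e_1,\dots,e_{k-1},e_k+ue_{k+1})$. The map $\pi_y$ sends this path to $u\mapsto[e_k+ue_{k+1}]$, so its derivative along the curve does not vanish.

Hence the pullback of the measure on $A_y$ by $\pi_y\circ\xi^k$ has the form $w(y,x)\,dm_k(x)$, with $w$ positive and continuous. Each $\rho(\gamma)$ maps $A_y$ affinely to $A_{\gamma y}$, so this is an affine structure. Finally, if $(y,x)=(\gamma^-,\gamma^+)$, then $\rho(\gamma)$ multiplies the coordinate $u$ by a number of modulus $e^{-\alpha_k(\lambda(\gamma))}$.
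\end{proof}

\begin{theorem}\label{thm:two curves}
Suppose that $\alpha_j\circ\lambda\ne\alpha_k\circ\lambda$ on $\Gamma$. Let $f$ be a homeomorphism between open arcs such that, for some $j'$ and $k'$, both of the maps
$$\xi^j(x)\mapsto(\xi')^{j'}(f(x))\qquad\text{and}\qquad\xi^k(x)\mapsto(\xi')^{k'}(f(x))$$
are locally bi-Lipschitz. Then $\rho(\Gamma)$ and $\rho'(\Gamma')$ are commensurable. If both maps are $C^1$ diffeomorphisms, then there is an automorphism $\tau$ of $\PSL(d,\Rb)$ such that $\xi'\circ f=\tau\circ\xi$ on the domain of $f$.
\end{theorem}

\begin{proof}
On a short $C^1$ arc, distance is comparable to arc length. So Theorem \ref{thm:pairs} applies to the structures from Lemma \ref{lem:arclength}. Together with Lemma \ref{lem:marked}, it gives a homeomorphism $\Phi$ and an automorphism $\tau$ such that $\rho'(\Phi\gamma\Phi^{-1})=\tau(\rho(\gamma))$ for all $\gamma$ in a finite index subgroup of $\Gamma$. This proves commensurability.

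Comparing attracting flags, we see that $\xi'\circ\Phi=\tau\circ\xi$ on a dense subset of $\Sb$, and hence everywhere. In the $C^1$ case, $\Phi$ may be chosen to extend $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $f=(\xi')^{-1}\circ\Psi\circ\xi:I\to\Sb$. Regard $\Fc$ as a submanifold of $\prod_k\Gr_k(\Rb^d)$. Let $V_k(x)$ be the vector whose $k$-th component is the positive unit tangent to $\xi^k(\Sb)$ at $\xi^k(x)$, and whose other components vanish. By Theorem \ref{thm:hitchin}(2), $V_k(x)$ is tangent to $\Fc$ and continuous in $x$. The curve $\xi$ is rectifiable, with $d\xi=\sum_kV_k\,dm_k$. By the chain rule,
$$d(\xi'\circ f)=\sum_kD\Psi(V_k)\,dm_k.$$
Taking the inner product with $V'_l$ shows that each $f^*m_l'$ is a linear combination of the $m_k$ with continuous coefficients. Using $\Psi^{-1}$, we see that each $m_k$ is likewise a combination of the $f^*m_l'$.

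Let $K$ be a maximal set of indices for which the structures $\mu^k$ are pairwise distinct, and define $K'$ in the same way for $\rho'$. Every $m_k$ is a positive continuous multiple of a measure with index in $K$, and similarly for $K'$. So there are continuous functions $b_{lk}$ and $c_{kl}$ on $I$ with
$$f^*m_l'=\sum_{k\in K}b_{lk}\,m_k\quad(l\in K')\qquad\text{and}\qquad m_k=\sum_{l\in K'}c_{kl}\,f^*m_l'\quad(k\in K).$$
The measures in each of the two families have full support, and are mutually singular by Lemma \ref{lem:singular}. It follows that, at every point of $I$, the matrices $(b_{lk})$ and $(c_{kl})$ have non-negative entries and are inverse to each other. Such a matrix has exactly one non-zero entry in each row and column. Since $I$ is connected, the positions of these entries are constant. Thus, for each $k\in K$, there is $k'\in K'$ such that $f^*m'_{k'}$ has a positive continuous density with respect to $m_k$.

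Since $\rho$ is not Fuchsian, its Jordan projections are not all proportional. So $K$ contains indices $j$ and $k$ with $\alpha_j\circ\lambda\ne\alpha_k\circ\lambda$. The result now follows from Theorem \ref{thm:two curves}.
\end{proof}

When $d=3$, the curve $\xi^1(\Sb)$ bounds a strictly convex domain $\Omega_\rho$ divided by $\rho(\Gamma)$, and $\xi^2(x)$ is its tangent line at $\xi^1(x)$.

\begin{corollary}\label{cor:convex}
Suppose that $d=3$ and that $\Omega_\rho$ is not an ellipse. If a $C^2$ diffeomorphism between open subsets of $\mathbb P(\Rb^3)$ maps an open arc of $\partial\Omega_\rho$ into $\partial\Omega_{\rho'}$, then it agrees on that arc with a projective transformation taking $\Omega_\rho$ to $\Omega_{\rho'}$.
\end{corollary}

\begin{proof}
The diffeomorphism induces a $C^1$ diffeomorphism between open subsets of the projectivized tangent bundle of $\mathbb P(\Rb^3)$, which is $\Fc$. Let $f$ and $\tau$ be as in the proof of Theorem \ref{thm:curves}, and recall that $\tau(\xi(\Sb))=\xi'(\Sb)$. The measure $f^*m_1'$ is equivalent to $m_1$. If $\tau$ were a duality, then $f^*m_1'$ would also be equivalent to $m_2$. This is impossible by Lemma \ref{lem:singular}, so $\tau$ is a projective transformation.
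\end{proof}

\end{document}
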